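\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{Classification of hyperk\"ahler ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify hyperk\"ahler metrics of dimension at least eight near a non-collapsed end with quadratic curvature decay. The end is not assumed to be part of a complete manifold, nor to converge to a cone at any rate. We show that it has a unique tangent cone and that it is determined by this cone and by the cohomology classes of the three K\"ahler forms, which can be arbitrary. In particular, ALE hyperk\"ahler ends of dimension at least eight are flat.
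\end{abstract}

\maketitle

\section{Introduction}

Complete Ricci-flat K\"ahler manifolds with Euclidean volume growth and quadratic curvature decay are by now well understood. In dimension four they are ALE \cite{BKN}, and the hyperk\"ahler ones were classified by Kronheimer \cite{Kronheimer}. In higher dimensions the tangent cone at infinity is unique \cite{CT,CM,DS} and is approached at a polynomial rate \cite{SZ}, and the manifolds asymptotic to a given cone were classified by Conlon and Hein \cite{CH}. These classifications depend on completeness. A Ricci-flat metric that is only defined near infinity usually has infinitely many free parameters, like the multipole moments of a harmonic function outside a ball. The Gibbons--Hawking ansatz shows that this is so even for hyperk\"ahler metrics in dimension four.

In this paper we determine all the hyperk\"ahler metrics defined near such an infinity in the remaining dimensions. By an \emph{end} we mean a connected hyperk\"ahler manifold $(M,g,\omega_1,\omega_2,\omega_3)$ with non-empty compact boundary which is complete as a metric space and has exactly one topological end. Nothing is assumed about the boundary. Two ends are \emph{isomorphic} if they have neighbourhoods of infinity related by a diffeomorphism preserving the triples of $2$-forms. Writing $\rho$ for the distance to $\partial M$, we consider ends which, outside a compact set, satisfy
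\begin{equation}\label{eq:hyp}
|\Rm|(x)\leq K\rho(x)^{-2},\qquad \Vol B\bigl(x,\tfrac12\rho(x)\bigr)\geq K^{-1}\rho(x)^{\dim M}
\end{equation}
for some constant $K$. Every tangent cone at infinity is then the cone over a compact $3$-Sasaki manifold $L$, and a neighbourhood of infinity is diffeomorphic to $L\times\R$. The classes of the three K\"ahler forms define the \emph{period} $\tau\in H^2(L;\R)\otimes\R^3$.

\begin{mtheorem}\label{thm:A}
Let $n\geq2$. An end of dimension $4n$ satisfying \eqref{eq:hyp} has a unique tangent cone at infinity. Passing to the link of this cone and to the period gives a bijection between isomorphism classes of such ends and isomorphism classes of pairs $(L,\tau)$, where $L$ is a compact connected $3$-Sasaki manifold of dimension $4n-1$ and $\tau\in H^2(L;\R)\otimes\R^3$.
\end{mtheorem}

Thus the ends with a given tangent cone depend on exactly $3b_2(L)$ parameters. The classification also gives their precise asymptotics.

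\begin{mtheorem}\label{thm:B}
Let $M$ be as in Theorem \ref{thm:A}, with tangent cone $C$. A neighbourhood of infinity in $M$ can be identified with one in $C$ so that the hyperk\"ahler triple is a convergent series of homogeneous terms of size $r^{-2k}$, $k\geq 0$, starting with the triple of $C$. If $\tau\neq0$, the rate $r^{-2}$ cannot be improved. If $\tau=0$, then $M$ is isomorphic to the end of $C$. In particular, if $\rho^2|\Rm|\to0$, then $M$ is flat.
\end{mtheorem}

The existence half of Theorem \ref{thm:A} is due to Bielawski and Foscolo \cite{BF}. They built twistor spaces out of Namikawa's universal Poisson deformation of the cone \cite{Namikawa:affine} and obtained families of asymptotically conical metrics, most of them incomplete. Our contribution is that for smooth links and $n\geq2$ there are no other ends. The closest earlier result is due to Kotani \cite{Kotani}, who recovers from a universal model the twistor space of an asymptotically conical hyperk\"ahler metric on a crepant resolution, under the assumption that the metric is algebraic in a suitable sense. We assume neither algebraicity nor the existence of a resolution. On the other hand, \eqref{eq:hyp} forces the link to be smooth, and we say nothing about cones with non-isolated singularities. For ALE K\"ahler ends, rigidity of the complex structure alone was studied in \cite{HRS}.

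The proof has two parts. We first identify the end, as a holomorphic symplectic manifold, with the end of a fibre of the universal Poisson deformation. For this we fill in the complex structure and study functions of polynomial growth by the method of Donaldson and Sun \cite{DS}. We then compare the given K\"ahler form with that of the model. The key fact is a one-sided maximum principle, Lemma \ref{lem:max}: the relative potential of two hyperk\"ahler metrics on a shell is controlled by its values on the \emph{outer} boundary alone. It takes the place of completeness. With it we can improve an approximate isometry from one scale to the next smaller one, as Sz\'ekelyhidi \cite{Sz} does for complete metrics on $\C^n$.

\section{Hyperk\"ahler cones and model ends}

Throughout the paper $n\geq2$. Given a hyperk\"ahler triple with complex structures $I,J,K$, we write $\omega=\omega_1$ and $\Omega=\omega_2+\sqrt{-1}\,\omega_3$. Holomorphic always refers to $I$. Hyperk\"ahler metrics are real analytic in holomorphic coordinates, since they are K\"ahler--Einstein.

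\subsection{Hyperk\"ahler cones}

Let $C=\R_+\times L$ be the cone over a compact connected $3$-Sasaki manifold of dimension $4n-1$, with radius $r$. We refer to \cite[Chapter 13]{BG} and \cite[Proposition 2.1]{BF} for the following facts. The link is Einstein with positive scalar curvature, so $b_1(L)=0$. The Reeb flow is part of an action of $\mathrm{SU}(2)$ and is $2\pi$-periodic. The space $\overline C=C\cup\{o\}$ is a normal affine variety with a symplectic singularity at $o$; in particular it is Cohen--Macaulay \cite{Beauville}. Its coordinate ring is $A=\bigoplus_{k\geq0}A_k$, where $A_k$ consists of the holomorphic functions that are homogeneous of degree $k$ in $r$. Only integers $k$ occur, and the spaces $A_k$ are mutually orthogonal in $L^2(L)$. The form $\Omega$ has weight $2$.

If $A_1\neq0$, then $L$ is the round sphere by Obata's theorem. If $o$ is a smooth point, the weights on its cotangent space are positive integers which $\Omega$ pairs to $2$, so again $A_1\neq 0$. Hence
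\begin{equation}\label{eq:flat}
\overline C=\HH^n\iff A_1\neq0\iff o\text{ is a smooth point of }\overline C.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $u$ be a bounded harmonic function on $\{0<r<1\}\subset C$ such that $\ddbar u$ is $J$-invariant. Then there are $\nu>0$ and $f\in A_2$ such that the real vector field $V$ with $\iota_V\Omega=df$ satisfies
\[
\bigl|\nabla^j(\ddbar u-\mathcal{L}_V\omega)\bigr|=O(r^{\nu-j})\quad\text{as }r\to0,\text{ for all }j\geq0.
\]
\end{lemma}

\begin{proof}
Expand $u$ into homogeneous harmonic functions. Their degrees form a discrete subset of $[0,\infty)$, and each of them has $J$-invariant $\ddbar$. The terms of degree greater than $2$ contribute to the error. By \cite[Theorem 2.14]{HS}, the terms of degree less than $2$ are pluriharmonic, and the term of degree $2$ is the sum of a pluriharmonic function and a homogeneous function $w$ of degree $2$ with holomorphic gradient. Put $V=\frac12\nabla w$, so that $\mathcal{L}_V\omega=\ddbar w$.

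The symmetric endomorphism $B=\nabla V$ commutes with $I$, and $\mathcal{L}_V\omega=2g(IB\,\cdot,\cdot)$. This form is $J$-invariant, so $B$ anticommutes with $J$ and with $K$. Therefore $\mathcal{L}_V\omega_2=g((JB+BJ)\,\cdot,\cdot)=0$, and likewise $\mathcal{L}_V\omega_3=0$. Thus $\iota_V\Omega$ is a closed holomorphic $1$-form of weight $2$, and it is the differential of an element of $A_2$.
\end{proof}

\subsection{Poisson deformations}

Put $H=H^2(L;\C)$. The singular locus of $\overline C$ has codimension at least $4$, and in this case Namikawa's theory takes the following form.

\begin{theorem}[Namikawa \cite{Namikawa:flops,Namikawa:affine}]\label{thm:Namikawa}
First order Poisson deformations of $\overline C$ are classified by the variation of $[\Omega]$ in $H$, and all elements of $H$ occur. The universal graded Poisson deformation of $\overline C$ is a flat $\C^\ast$-equivariant family $\mathfrak X\to H$, where $H$ has weight $2$, whose Kodaira--Spencer map is the identity.
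\end{theorem}

Choose homogeneous generators $x_1,\dots,x_m$ of $A$, of degrees $e_1,\dots,e_m\geq 1$, and lift them to $\mathfrak X$. The fibres become subvarieties $X_\lambda\subset\C^m$. The weighted degree filters $\C[X_\lambda]$ with associated graded ring $A$, so $X_\lambda$ is normal and irreducible. The weighted dilation by $R^{-1}$ maps $(X_\lambda,R^{-2}\Omega)$ to $(X_{\lambda/R^2},\Omega)$, and the family is smooth along $C$. It follows that $X_\lambda$ is diffeomorphic to $L\times\R$ near infinity, in a way that is canonical up to isotopy. The class of $\Omega$ near infinity is a holomorphic function of $\lambda$ which is homogeneous of degree one, so it equals $\lambda$.

We need to know that filtered Poisson algebras close to $A$ occur in this family. Give $t$ degree $1$. Let $\mathcal H$ be the scheme parametrising graded quotients of $\C[x_1,\dots,x_m,t]$ with the Hilbert function of $A[t]$, equipped with a $\C[t]$-linear Poisson bracket of degree $-2$. A bracket is determined by the elements $\{x_j,x_l\}$, so $\mathcal H$ is a closed subscheme of a vector bundle over a multigraded Hilbert scheme. The latter embeds in a product of finitely many Grassmannians \cite{HaSt}. Let $h_0\in\mathcal H$ be the point $A[t]$, and let $\Gamma$ be the linear algebraic group of graded $\C[t]$-algebra automorphisms of $\C[x,t]$. Pulling back $\mathfrak X$ by $t\mapsto t^2\lambda$ and acting by $\Gamma$ defines a morphism $a\colon\Gamma\times H\to\mathcal H$.

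\begin{lemma}\label{lem:open}
The map $a$ sends every neighbourhood of $(1,0)$ onto a neighbourhood of $h_0$, in the analytic topology.
\end{lemma}

\begin{proof}
A Zariski tangent vector at $h_0$ is a finite sum $\sum_{j\geq0}t^j\theta_j$, where $\theta_j$ is an embedded first order Poisson deformation of $\overline C\subset\C^m$ of weight $-j$. By Theorem \ref{thm:Namikawa}, $\theta_j$ is trivial as an abstract deformation if $j\neq2$, and $\theta_2$ becomes trivial after subtracting a tangent vector to $H$. A trivial deformation of weight $-j$ is induced by a polynomial vector field $v$ on $\C^m$ of weight $-j$, and $t^jv$ lies in the Lie algebra of $\Gamma$. So $da$ is surjective at $(1,0)$. Embed the germ $(\mathcal H,h_0)$ in its Zariski tangent space. The composite of $a$ with this embedding is a submersion, and the claim follows.
\end{proof}

\subsection{The model ends}

The next statement is the construction of \cite[Theorem B]{BF} in the case of a compact link, together with the computation of the period.

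\begin{prop}\label{prop:model}
Let $\tau\in H^2(L;\R)\otimes\R^3$ and $\lambda=\tau_2+\sqrt{-1}\,\tau_3$. On the complement $M_C(\tau)$ of a compact subset of $X_\lambda$ there is a K\"ahler form $\omega'$ such that $(\omega',\Omega)$ is hyperk\"ahler with period $\tau$. Under the weighted dilations of $\C^m$, $R^{-2}(\omega',\Omega)$ converges smoothly on compact subsets of $C$ to the cone structure as $R\to\infty$. The expansion in Theorem \ref{thm:B} holds for $M_C(\tau)$.
\end{prop}

\begin{proof}
To each real section $s$ of $H\otimes\cO(2)\to\PP^1$, \cite{BF} associates a twistor space whose fibre over $\zeta\in\C$ is the smooth locus of $X_{s(\zeta)}$. For $s=0$ it contains the twistor lines of $C$. By the implicit function theorem these deform to twistor lines for small $s$, and the resulting metric is positive definite. Over a compact annulus of $C$ the deformed lines are locally unique and depend real analytically on $s$ and on their value at $\zeta=0$. We obtain a K\"ahler form on an annulus in $X_{s(0)}$, depending real analytically on $s$.

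Given any $s$, apply this to $R^{-2}s$ for all large $R$ and dilate by $R$. By local uniqueness the forms agree on overlaps, and they define $\omega'$ near infinity in $X_{s(0)}$. The holomorphic symplectic form of the fibre over $\zeta$ has class $s(\zeta)$, and the connected group $\mathrm{SU}(2)$ acts trivially on $H$. Hence the period is an injective linear function of $s$, with $\tau_2+\sqrt{-1}\,\tau_3=s(0)$. Real sections form a space of dimension $3b_2(L)$, so every $\tau$ occurs.

Finally, identify $X_\lambda$ with $C$ near infinity by nearest point projection for a dilation invariant real analytic metric on $\C^m\setminus\{0\}$. The Taylor series in $s$ then converges for large $r$, and its term of order $k$ is homogeneous of size $r^{-2k}$.
\end{proof}

We choose $M_C(\tau)$ connected. If $\overline C=\HH^n$, then $\tau=0$, and we take $M_C(0)$ to be all of $\HH^n$.

\section{The holomorphic symplectic structure of an end}

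From now on $M$ is an end of dimension $4n$ satisfying \eqref{eq:hyp}.

\subsection{Tangent cones}

The following is standard for complete manifolds. We include the argument because $M$ has a boundary.

\begin{lemma}\label{lem:cones}
There is a proper smooth function $r$ on $M$ with $r/\rho\to1$ at infinity and the following property. Every sequence $R_i\to\infty$ has a subsequence along which $M$, with the triple $R_i^{-2}\omega_a$ and the function $r/R_i$, converges smoothly on annuli to a hyperk\"ahler cone with compact connected link and to its radius.
\end{lemma}

\begin{proof}
Write $d=4n$. Add to $\rho$ a constant $c>0$ such that $\Delta\rho\leq(d-1)/c$ along $\partial M$. Since $M$ is Ricci-flat, Laplacian comparison gives $\Delta\rho\leq(d-1)/\rho$ in the sense of distributions. Thus $\Delta\rho^{2-d}$ is a non-negative measure. Its push-forward by $\rho$ is $-(d-2)\,b'$, where $b(t)$ is $t^{1-d}$ times the area of $\{\rho=t\}$. So $b$ is non-increasing. Hence $\Vol\{\rho\leq t\}=O(t^d)$, and the mass of $\Delta\rho^{2-d}$ on $\{\rho>t\}$ tends to $0$. This mass is invariant under scaling.

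By \eqref{eq:hyp} and the volume bound, rescaled annuli are covered by a bounded number of balls of bounded geometry \cite{CGT}. Along a subsequence they converge smoothly to a hyperk\"ahler manifold, and $\rho/R_i$ converges to a proper function $\rho_\infty$ with values in $(0,\infty)$. The function $\rho_\infty^{2-d}$ is harmonic, so $\rho_\infty$ is smooth. It is $1$-Lipschitz and decreases at unit speed along some geodesic from each point, so $|\nabla\rho_\infty|=1$ and $\Delta\rho_\infty=(d-1)/\rho_\infty$. Bochner's formula now gives $\nabla^2\rho_\infty^2=2g$. The limit is therefore a cone with compact link.

Consequently, on the annuli $\{2^{j-1}<\rho<2^{j+2}\}$ there are smooth functions $r_j$ such that $r_j/\rho\to1$ and $\nabla^2r_j^2-2g\to0$ with all scaled derivatives. Patching them with a partition of unity gives $r$. It has no critical points near infinity, and its level sets there are connected because $M$ has one end.
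\end{proof}

We say that functions or tensors converge \emph{at scale $R_i$} if they converge smoothly on compact subsets of the cone under the identifications of Lemma \ref{lem:cones}.

\subsection{Functions of polynomial growth}

The function $r^2$ is strictly plurisubharmonic near infinity. By Rossi's theorem \cite{Rossi}, a neighbourhood of infinity is the complement of a compact set in a normal Stein space $X$ with finitely many singular points. For large $R$ let $\Sigma_R=\{r=R\}$, and let $X_R\subset X$ be the relatively compact domain it bounds. We do not extend the metric to $X$.

By Hartogs' theorem $\Omega$ extends to $X_{reg}$. The extension is non-degenerate, since $X$ contains no compact divisor. As $\dim_\C X\geq4$, the form $\Omega$ extends to a resolution \cite{Flenner}. So $X$ has symplectic singularities and is Cohen--Macaulay \cite{Beauville}. By \cite{AG} it follows that
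\begin{equation}\label{eq:H1}
H^1\bigl(\{R<r<R'\},\cO\bigr)=0\qquad\text{for large }R<R'.
\end{equation}
The Riemannian volume form is a constant multiple of $\Omega^n\wedge\overline\Omega{}^n$, and it extends to a locally finite measure $\mu$ on $X$. For a holomorphic function $F$ on $X_R$ put
\[
\|F\|_R^2=R^{-4n}\int_{X_R}|F|^2\,d\mu,
\]
and use the same notation on cones. Suppose that $M$ converges to $C$ at scale $R_i$ and that $\|F_i\|_{bR_i}$ is bounded. Then a subsequence converges to a holomorphic function $f$ on $\{r<b\}$ with $\|f\|_b\leq\liminf\|F_i\|_{bR_i}$. By the maximum principle no mass concentrates at the vertex, so $\|F_i\|_{tR_i}\to\|f\|_t$ for $t<b$.

The next two results follow \cite[\S 3]{DS}.

\begin{lemma}\label{lem:three}
\begin{enumerate}
\item[(i)] If $M$ converges to $C$ at scale $R_i$, every $f\in A$ is the limit of holomorphic functions $F_i$ on $X_{4R_i}$ with $\|F_i\|_{4R_i}$ bounded.
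\item[(ii)] Let $p>0$ not be an integer. There is $R(p)$ such that, for $R\geq R(p)$ and $F$ holomorphic on $X_{2R}$,
\[
\|F\|_{2R}\leq2^p\|F\|_R\quad\Longrightarrow\quad\|F\|_R\leq2^p\|F\|_{R/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\psi$ be a smooth strictly plurisubharmonic function on $X$ equal to $r^2$ near infinity. The regular part of $X_{4R_i}$ carries a complete K\"ahler metric, and $\Omega^n$ trivialises its canonical bundle. We apply the $L^2$ estimate of \cite{Demailly} with the uniformly bounded weight $R_i^{-2}\psi$. It solves $\dbar v=\beta$, for every $\dbar$-closed $(0,1)$-form $\beta$, with $\|v\|_{L^2}\leq c\|\beta\|_{L^2}$. Here $\beta$ is measured with $R_i^{-2}\ddbar\psi$ and $c$ is independent of $i$.

Let $\chi_\varepsilon$ be a standard cut-off function on $C$ which vanishes for $r<\varepsilon$ and equals $1$ for $r>2\varepsilon$. Transplant $\chi_\varepsilon f$ to $X_{4R_i}$ and take $\beta=\dbar(\chi_\varepsilon f)$. As $i\to\infty$, the rescaled norm of $\beta$ tends to $\|f\dbar\chi_\varepsilon\|_{L^2(C)}=O(\varepsilon^{2n-1})$. The functions $\chi_\varepsilon f-v$ extend over the singular points by normality. Letting $\varepsilon\to0$ slowly gives $F_i$.

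(ii) Otherwise there are counterexamples with $R_i\to\infty$ and $\|F_i\|_{R_i}=1$. A limit $f$ satisfies $\|f\|_2\leq2^p$, $\|f\|_1=1$ and $\|f\|_{1/2}\leq2^{-p}$. Since $\|f\|_t^2=\sum_k\|f_k\|_1^2\,t^{2k}$, we have $\|f\|_1^2\leq\|f\|_2\|f\|_{1/2}$, with equality only if $f$ is homogeneous. So $f$ is homogeneous of degree $p$, which is impossible.
\end{proof}

Let $P_k$ be the space of holomorphic functions on $X$ with $\|F\|_R=O(R^{k+1/2})$, and let $P=\bigcup_kP_k$.

\begin{prop}\label{prop:P}
Suppose that $M$ converges to $C$ at scale $R_i$. Then $\dim P_k=\dim A_{\leq k}$, and bases of $P_k$ which are orthonormal for $\|\cdot\|_{R_i}$ subconverge to orthonormal bases of $A_{\leq k}$. Moreover $P_kP_l\subset P_{k+l}$ and $\{P_k,P_l\}\subset P_{k+l-2}$.
\end{prop}

\begin{proof}
Let $0\neq F\in P_k$ and $p=k+\frac34$. If $\|F\|_R>2^p\|F\|_{R/2}$ for some $R\geq R(p)$, then by Lemma \ref{lem:three}(ii) the same holds at $2R,4R,\dots$, contradicting the growth of $F$. So $\|F\|_R\leq2^p\|F\|_{R/2}$ for all $R\geq R(p)$. Hence, on any tangent cone, normalised elements of $P_k$ subconverge to polynomials of degree at most $k$, and orthonormal families have orthonormal limits. This gives $\dim P_k\leq\dim A_{\leq k}$. It also gives $\limsup\|F\|_{2R}/\|F\|_R\leq2^k$. Therefore $|F|+r|\nabla F|=O(r^{k+\varepsilon})$ for every $\varepsilon>0$, which proves the last assertion.

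For the opposite inequality, Lemma \ref{lem:three}(i) provides spaces $E_i$ of holomorphic functions on $X_{4R_i}$, of dimension $\dim A_{\leq k}$, converging to $A_{\leq k}$. Put $q=k+\frac12$. For large $i$ every $F\in E_i$ satisfies $\|F\|_{2R_i}\leq2^q\|F\|_{R_i}$. Iterating Lemma \ref{lem:three}(ii) gives $\|F\|_R\leq cR^q\|F\|_{R(q)}$ for $R(q)\leq R\leq R_i$, with $c$ independent of $i$. Bases of $E_i$ which are orthonormal for $\|\cdot\|_{R(q)}$ therefore subconverge on $X$ to an orthonormal family in $P_k$.
\end{proof}

\subsection{Identification with a Poisson deformation}

We call a biholomorphism $\Phi\colon X\to X_\lambda$ \emph{filtered} if it preserves $\Omega$ and identifies $\C[X_\lambda]_{\leq k}$ with $P_k$ for every $k$.

\begin{prop}\label{prop:ident}
Suppose that $M$ converges to $C$ at scale $R_i$. After passing to a subsequence, there are $\tau\in H^2(L;\R)\otimes\R^3$ and filtered biholomorphisms $\Phi_i\colon X\to X_\lambda$, where $\lambda=\tau_2+\sqrt{-1}\,\tau_3$, such that:
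\begin{enumerate}
\item[(i)] the dilated maps $R_i^{-1}\cdot\Phi_i$ converge at scale $R_i$ to the inclusion $C\subset\C^m$;
\item[(ii)] $\Phi_i^\ast\tau_1=[\omega]$ near infinity.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop:P} there are $F^i_j\in P_{e_j}$ converging to $x_j$ at scale $R_i$. For fixed $k$ and large $i$, the monomials in $F^i_1,\dots,F^i_m$ of weighted degree at most $k$ span $P_k$. Put $e=\max e_j$. We conclude that every $P_k$ is spanned by products of elements of $P_{l_1},\dots,P_{l_s}$ with all $l_\alpha\leq e$ and $\sum l_\alpha\leq k$. So once $i$ is large enough for the monomials to span $P_k$ for $k\leq e$, they do so for all $k$.

For such $i$ the Rees algebra $\bigoplus_kP_kt^k$ is a quotient of $\C[x,t]$. With the bracket of $R_i^{-2}\Omega$ it defines a point $h_i\in\mathcal H$. The relations in each degree and the brackets of the generators converge, so $h_i\to h_0$. By Lemma \ref{lem:open}, $h_i=a(\gamma_i,\lambda_i')$ with $\gamma_i\to1$ and $\lambda_i'\to0$. Set $t=1$, dilate by $R_i$ and put $\lambda_i=R_i^2\lambda_i'$. We obtain isomorphisms of filtered Poisson algebras $\C[X_{\lambda_i}]\cong P$, and hence holomorphic maps $\Phi_i\colon X\to X_{\lambda_i}$ satisfying (i).

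To see that these are biholomorphisms, consider the natural map $X\to\Spec P$. Let $y_l\in X$ tend to infinity, and pass to a tangent cone at scale $r(y_l)$. Apply the preceding construction at that scale. The resulting generators of $P$ converge to an embedding of the cone, so they separate $y_l$ from all other points of $\{\varepsilon r(y_l)\leq r\leq r(y_l)\}$. By the maximum principle they are small on $X_{\varepsilon r(y_l)}$, while their value at $y_l$ stays away from $0$. It follows that a point with $r$ large is not identified with any other point of $X$. The generators tend to $0$ on a fixed compact set and lie in a fixed finite-dimensional space, so some fixed element of $P$ is unbounded along $y_l$. Hence the map is proper. It is therefore finite and bimeromorphic onto the normal variety $\Spec P$, which has dimension $2n$, and so it is an isomorphism.

Let $\tau^i$ be the period of $M$, transported by $\Phi_i$ to the end of $X_{\lambda_i}$ and regarded as an element of $H^2(L;\R)\otimes\R^3$. Then $\tau^i_2+\sqrt{-1}\,\tau^i_3=\lambda_i$. The map $\Phi_i\circ\Phi_j^{-1}$ preserves the filtrations. Its dilates therefore converge to a graded automorphism of $\overline C$, which induces the same map on the cohomology of the ends and so takes $\tau^j$ to $\tau^i$. Graded automorphisms form a linear algebraic group, which acts on $H^2(L;\R)$ through its finite group of components. Thus $\tau^i$ takes finitely many values, and we pass to a subsequence on which it is constant.
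\end{proof}

\section{Rigidity of the metric}

\subsection{A one-sided maximum principle}

The following lemma is false for $n=1$, and it is false for Ricci-flat K\"ahler metrics in every dimension.

\begin{lemma}\label{lem:max}
Let $(\omega,\Omega)$ and $(\omega',\Omega)$ be hyperk\"ahler structures on a compact shell $\{t_0\leq r\leq t_1\}$ of dimension $4n\geq8$. Suppose that $dr\neq0$, that $\ddbar r$ is positive on the complex tangent spaces of the level sets of $r$, and that $\omega'=\omega+\ddbar u$. Then $\max_{\{r=t\}}u$ is non-decreasing in $t$ and $\min_{\{r=t\}}u$ is non-increasing.
\end{lemma}

\begin{proof}
Let $y$ be a maximum point of $u$ on $\{r=t\}$. There $du=c\,dr$ for some $c\in\R$, and the Hessian of $u-cr$ is non-positive on the tangent space of the level set. Hence $\ddbar u\leq c\,\ddbar r$ on the complex tangent space $D$. As $n\geq2$, $D$ contains a quaternionic line $\Pi$ of the structure $(\omega,\Omega)$.

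On any complex $2$-plane we have $\frac12\Omega\wedge\overline\Omega\leq(\omega')^2$, because $|\Omega(v_1,v_2)|\leq1$ for unit vectors of a hyperk\"ahler metric. On $\Pi$ we have $\frac12\Omega\wedge\overline\Omega=\omega^2$. If $c<0$, then $0<\omega'|_\Pi<\omega|_\Pi$, which contradicts these two relations. So $c\geq0$.

Following a curve from $y$ transverse to the level sets, we see that the continuous function $\max_{\{r=t\}}u$ has non-negative lower right Dini derivative at every $t<t_1$. It is therefore non-decreasing. For the minimum, exchange $\omega$ and $\omega'$.
\end{proof}

\subsection{Improving an approximate isometry}

Fix $C$ and $\tau$ as in Proposition \ref{prop:ident}, and let $\omega'$ be the K\"ahler form of the model $M'=M_C(\tau)\subset X_\lambda$. Let $\Phi\colon X\to X_\lambda$ be filtered, let $R$ be large, and put $N_R=\{R/2\leq r\leq2R\}$. If $\Phi(N_R)\subset M'$ and $\sigma=\Phi^\ast\omega'-\omega$ is exact on $N_R$, we set
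\[
\delta(\Phi,R)=\sum_{j=0}^{2n}R^j\sup_{N_R}|\nabla^j\sigma|_g .
\]
Otherwise we set $\delta(\Phi,R)=\infty$. By Propositions \ref{prop:model} and \ref{prop:ident}, the maps constructed in the latter satisfy
\begin{equation}\label{eq:start}
\delta(\Phi_i,R_i)\to0 .
\end{equation}

\begin{lemma}\label{lem:spread}
Let $\Phi_i$ be any filtered maps with $\delta(\Phi_i,R_i)\to0$, and suppose that $M$ converges to a cone $\widehat C$ at scale $R_i\to\infty$. Then, along a subsequence, every compact subset of $\widehat C$ is eventually mapped into $M'$, and $R_i^{-2}(\Phi_i^\ast\omega'-\omega)\to0$ at scale $R_i$.
\end{lemma}

\begin{proof}
Put $\Psi_i=R_i^{-1}\cdot\Phi_i$. Suppose first that $\Psi_i$ is unbounded on $N_{R_i}$. The maps are almost isometric there, and the rescaled model is almost Euclidean far from the origin. In the limit an annulus of $\widehat C$ immerses isometrically in $\HH^n$. Then $\widehat C$ is flat with trivial holonomy, so it is $\HH^n\setminus\{0\}$. All tangent cones have the same Hilbert function by Proposition \ref{prop:P}, so $\overline C=\HH^n$ by \eqref{eq:flat}. In this case we compose $\Phi_i$ with a translation, which does not change $\Phi_i^\ast\omega'$. We may thus assume that $\Psi_i$ is bounded on $N_{R_i}$.

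The components of $\Psi_i$ lie in the spaces $P_{e_j}$. By Proposition \ref{prop:P}, a subsequence converges on all of $\widehat C$ to a polynomial map $\Psi\colon\widehat C\cup\{o\}\to\overline C$ such that $\Psi^\ast$ does not raise degrees. Since $\Phi_i$ embeds $N_{R_i}$ almost isometrically in $M'$, the image of an interior point of the limiting annulus is at distance at least $cR_i$ from the complement of $M'$. So $\Psi$ is a local isometry on the open annulus. In particular $\Psi^\ast$ is injective, and it is bijective because the Hilbert functions agree.

If $\overline C\neq\HH^n$, the isomorphism $\Psi$ matches the singular points, so it maps $\widehat C$ onto $C$. If $\overline C=\HH^n$, then $M'=\HH^n$. In both cases the first assertion follows. The second holds because $\Psi$ is an isometry by real analyticity.
\end{proof}

\begin{prop}\label{prop:improve}
There are $\delta_0>0$, $\Lambda_0\geq2$ and $R_0$ with the following property. If $R\geq R_0$ and $\delta(\Phi,R)\leq\delta_0$, then there are $\Lambda\in[2,\Lambda_0]$ and a filtered map $\Phi'$ such that $\delta(\Phi',R/\Lambda)\leq\frac12\delta(\Phi,R)$.
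\end{prop}

\begin{proof}
Suppose not. Then there are $R_i\to\infty$ and $\Phi_i$ with $\delta_i=\delta(\Phi_i,R_i)\to0$ for which the conclusion fails for every $\Lambda\in[2,i]$. Pass to a tangent cone $\widehat C$ and to the subsequence of Lemma \ref{lem:spread}. Rescale the forms and $r$ so that $R_i$ becomes $1$. There are $\varepsilon_i\to0$ such that $\sigma_i=\Phi_i^\ast\omega'-\omega$ is defined and exact on $\{\varepsilon_i<r<2\}$, and such that \eqref{eq:H1} and Lemma \ref{lem:max} apply to this shell. If $\delta_i=0$, then $\sigma_i=0$ by real analyticity, and the conclusion holds with $\Phi'=\Phi_i$. So $\delta_i>0$ for large $i$.

\emph{A potential controlled on the outer boundary.} Let $\Sigma=\{r=1\}$. By Hodge theory the pull-back of $\sigma_i$ to $\Sigma$ has a primitive of Sobolev norm $O(\delta_i)$ in $H^{2n}$. As $b_1(\Sigma)=0$, it is the pull-back of a real primitive $\alpha_i$ of $\sigma_i$ on the shell. By \eqref{eq:H1}, $\alpha_i^{0,1}=\dbar v_i$ for some function $v_i$.

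The CR structures on $\Sigma$ converge smoothly to that of the link of $\widehat C$. The Kohn--Rossi group $H^{0,1}_b$ of this link is the local cohomology $H^2_{\{o\}}(\cO)$ \cite{Yau}, which vanishes. Kohn's subelliptic estimates for $\Box_b$ on $(0,1)$-forms \cite{FK} hold uniformly under small smooth perturbations of the CR structure. So for large $i$ the operator $\Box_b$ is invertible on $(0,1)$-forms, with uniform bounds (cf.\ \cite{Tanaka}). We obtain functions $w_i$ on $\Sigma$ with $\dbar_bw_i=\dbar_bv_i$ and $\|w_i\|_{H^{2n}}=O(\delta_i)$. Since $2n>\frac12\dim\Sigma$, also $\sup|w_i|=O(\delta_i)$.

The CR function $v_i-w_i$ extends holomorphically to the domain bounded by $\Sigma$, smoothly up to the boundary \cite{KR}. Subtracting the extension, we may assume that $v_i=w_i$ on $\Sigma$. Then $u_i=2\operatorname{Im}v_i$ satisfies $\sigma_i=\ddbar u_i$ on $\{\varepsilon_i<r\leq1\}$ and $|u_i|\leq c\,\delta_i$ on $\Sigma$. By Lemma \ref{lem:max},
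\[
|u_i|\leq c\,\delta_i\qquad\text{on all of }\{\varepsilon_i<r\leq1\}.
\]

\emph{The linearised problem.} The forms $\omega$ and $\omega+\sigma_i$ have the same volume form. Hence $u_i$ solves the linear elliptic equation
\[
\ddbar u_i\wedge\sum_{j=0}^{2n-1}\omega^j\wedge(\omega+\sigma_i)^{2n-1-j}=0,
\]
whose coefficients converge smoothly by Lemma \ref{lem:spread}. So a subsequence of $u_i/\delta_i$ converges smoothly on compact subsets of $\{0<r<1\}\subset\widehat C$ to a bounded harmonic function $u$. The hyperk\"ahler condition gives $\bigl((\omega+\sigma_i)^{-1}\omega_2\bigr)^2=-1$. Its linearisation says that $\omega^{-1}\ddbar u$ anticommutes with $K$, that is, $\ddbar u$ is $K$-invariant. Being of type $(1,1)$, it is also $J$-invariant. Let $f$, $V$ and $\nu$ be given by Lemma \ref{lem:linear}.

\emph{The correction.} By Proposition \ref{prop:P} there are $F_i\in P_2$ converging to $f$. Their Hamiltonian vector fields converge to $V$. The derivation $\{F_i,\cdot\}$ preserves each finite-dimensional space $P_k$. So the flow $\psi_i^s$ is defined on $X$ for all $s$ and preserves $\Omega$ and the filtration. Put $\Phi_i'=\Phi_i\circ\psi_i^{-\delta_i}$. On compact annuli in $\{0<r<1\}$ the form $(\Phi_i')^\ast\omega'-\omega$ is eventually defined and exact, and
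\[
\delta_i^{-1}\bigl((\Phi_i')^\ast\omega'-\omega\bigr)\longrightarrow\ddbar u-\mathcal{L}_V\omega .
\]
Hence $\limsup_i\delta_i^{-1}\delta(\Phi_i',R_i/\Lambda)\leq c'\Lambda^{-\nu}$ for every $\Lambda\geq4$, with $c'$ independent of $\Lambda$. For a large fixed $\Lambda$ this is a contradiction.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We show that $M$ is isomorphic to $M'=M_C(\tau)$. Increase $R_0$ so that $N_R$ is defined for all $R\geq R_0/\Lambda_0$. Start from \eqref{eq:start} and apply Proposition \ref{prop:improve} repeatedly, until the scale drops below $R_0$. We obtain filtered maps $\Phi_i'$ and radii $R_i'\in[R_0/\Lambda_0,R_0]$ with $\delta(\Phi_i',R_i')\to0$. We may assume that $R_i'\to R_\ast$. Then $(\Phi_i')^\ast\omega'\to\omega$ on a fixed collar $U$ of $\Sigma_{R_\ast}$.

If $\Phi_i'$ is unbounded on $U$, then $U$ immerses isometrically in $\HH^n$. By real analyticity $M$ is then flat, with trivial holonomy near infinity, and $\overline C=\HH^n$. In this case we compose with translations. So we may assume that $\Phi_i'$ is bounded on $U$. Its components lie in fixed finite-dimensional spaces, and a subsequence converges on $X$ to a map $\Phi\colon X\to X_\lambda$ with $\Phi^\ast\C[X_\lambda]_{\leq k}\subset P_k$. As in Lemma \ref{lem:spread}, $\Phi$ maps $U$ into $M'$ and $\Phi^\ast\omega'=\omega$ on $U$. So $\Phi^\ast$ is injective, and by equality of dimensions $\Phi$ is a filtered biholomorphism.

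The set $\Phi^{-1}(M')$ is connected, has compact complement and contains $\Sigma_{R_\ast}$. Hence the unbounded component of $\Phi^{-1}(M')\cap\{r>R_\ast\}$ meets $U$. By real analyticity $\Phi^\ast\omega'=\omega$ on this component. As $\Phi$ preserves $\Omega$, it is an isomorphism of ends. In particular the tangent cone of $M$ is unique.

Every pair $(L,\tau)$ occurs by Proposition \ref{prop:model}. Given an isomorphism between two model ends, a sequence of its blow-downs converges to an isomorphism of the cones. This induces the same map on cohomology, so it matches the periods. Conversely, suppose that $(L,\tau)$ and $(\widetilde L,\widetilde\tau)$ are isomorphic. Then the model end of the second pair converges to $C$, with period $\tau$. By (i) and (ii), Proposition \ref{prop:ident} applied to this end returns the same $\tau$, and the argument above shows that it is isomorphic to $M_C(\tau)$.
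\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The expansion follows from Theorem \ref{thm:A} and Proposition \ref{prop:model}, and $M_C(0)$ is the end of $C$. Suppose that in some identification the triple differs from the conical one by $o(r^{-2})$. Its integrals over the dilates of a fixed $2$-cycle then tend to zero, so $\tau=0$. Finally, if $\rho^2|\Rm|\to0$, then $C$ is flat and $L$ is a spherical space form. Thus $H^2(L;\R)=0$ and $M$ is flat near infinity, hence everywhere.
\end{proof}

\section{Examples and applications}

\subsection{Minimal nilpotent orbits}

Let $C$ be the minimal nilpotent orbit of a simple complex Lie algebra other than $\mathfrak{sl}_2$, so that $L$ is a homogeneous $3$-Sasaki manifold \cite[Chapter 13]{BG}. Outside type $A$ we have $b_2(L)=0$. The cone is then rigid at infinity: it is the only end having $C$ as a tangent cone.

For $\mathfrak{sl}_{n+1}$ we have $b_2(L)=1$, and restriction from $T^\ast\PP^n$ to $L$ is an isomorphism on $H^2$. Calabi's metrics \cite{Calabi}, with their scalings and hyperk\"ahler rotations, realise all non-zero periods. So every end with this tangent cone is either conical or the end of one of Calabi's complete metrics. In particular it is $\mathrm{SU}(n+1)$-invariant, although no symmetry was assumed.

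\subsection{Toric cones}

Let a torus $T$ act linearly on $\HH^N$, and freely on the zero set of the hyperk\"ahler moment map away from the origin. Let $C$ be the quotient of this set, and assume that its dimension is at least eight. Near infinity, the quotient at a level $\xi\in\mathfrak t^\ast\otimes\R^3$ is an end with tangent cone $C$. By the Duistermaat--Heckman formula, its period is, up to a universal constant, the image of $\xi$ under the characteristic map $\mathfrak t^\ast\to H^2(L;\R)$.

Whenever this map is onto, Theorem \ref{thm:A} shows that every end with tangent cone $C$ is the end of a toric hyperk\"ahler quotient. This applies to the $3$-Sasaki $7$-manifolds of \cite{BGMR}, which have arbitrary second Betti number. So already in dimension eight there is no bound on the number of parameters that is independent of the cone.

\subsection{The hypotheses}

In dimension four $H^2(L;\R)=0$, and Theorem \ref{thm:A} fails. Kronheimer's metrics \cite{Kronheimer} and the further ALE ends of \cite{BF} are not flat. More generally, any harmonic function $\frac1{2|x|}+O(|x|^{-3})$ outside a ball in $\R^3$ defines a Gibbons--Hawking end asymptotic to $\R^4$.

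The product of one of these ends with a flat torus $T^{4n-4}$ has quadratic curvature decay. So the volume condition in \eqref{eq:hyp} cannot be dropped.

Finally, the theorem has no analogue for Ricci-flat K\"ahler metrics. Calabi's metric on the canonical bundle of $\PP^{2n-1}$ \cite{Calabi} lifts to a non-flat Ricci-flat K\"ahler metric outside a ball in $\C^{2n}$. This metric is asymptotically Euclidean and its K\"ahler form is exact.

\end{document}
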